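# Modified wave operators for the Einstein–Klein–Gordon system with large scattering data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the final state problem for the full Einstein–Klein–Gordon system in 3+1 dimensions, without symmetry or smallness assumptions. The data are any rapidly decreasing Klein–Gordon amplitude at timelike infinity and any gravitational news tensor at null infinity decaying like $|u|^{-1-\delta}$. We construct a future causally geodesically complete solution, with asymptotically flat Cauchy surface $\mathbb R^3$, that attains these data. The logarithmic phase correction is explicit, and the ADM energy–momentum equals that of the data. The vacuum equations are included.

## 1. Introduction

With $8\pi G=1$ and unit mass, the Einstein–Klein–Gordon system is

$$\operatorname{Ric}(g)=S:=d\phi\otimes d\phi+\tfrac12\phi^2g,\qquad \Box_g\phi=\phi. \tag{1}$$

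### 1.1 Previous results

Minkowski space is stable in vacuum [CK, LR, HV] and for (1) (LeFloch–Ma [LM], Ionescu–Pausader [IP]). Small solutions of (1) undergo modified scattering [IP]; see also [MWZ]. The converse problem is to show that prescribed asymptotic behaviour occurs.

For the coupling of gravity to a massive field, this has been done for models with small data. Ouyang [Ou] and Chen–Lindblad [CL] constructed modified wave operators for wave–Klein–Gordon systems. These systems replace $g$ by a scalar and discard the gravitational self-interaction and the constraints. Models of the self-interaction were treated by Lindblad–Schlue [LS] and Yu [Yu]. Large scattering data have been handled for Maxwell–Schrödinger [GV] and massless Maxwell–Klein–Gordon [DMWY].

For the vacuum Einstein equations there are scattering constructions:

- for small data in space dimension at least four [Wa];
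- near a conformally regular timelike infinity [Fr, CP];
- for black holes with exponentially decaying data [DHR];
- near spacelike infinity [KK].

To my knowledge, no wave operator has been constructed for (1), even for small data. The theorem below also appears to be new in vacuum.

### 1.2 The theorem

Let $X=(t,x)$, $\eta=\operatorname{diag}(-1,1,1,1)$ and $\Box=-\partial_t^2+\Delta$. Dot products of four-vectors and index positions refer to $\eta$, except in $g^{\alpha\beta}$ and in the connection and curvature of $g$. Put

$$r=|x|,\quad \omega=x/r,\quad u=t-r,\quad s=\sqrt{t^2+r^2},$$
$$\tau_\pm=1+\max(\pm u,0),\quad \tau=\tau_+\tau_-=1+|u|,\quad q=\tau/s .$$

For $t>r$ put $\rho=\sqrt{t^2-r^2}$ and $y=X/\rho$. Then $y$ lies in the unit hyperboloid $\mathbb H$, which has volume form $dy$ and distance $d$. Fix a smooth $\chi:\mathbb R\to[0,1]$ with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. Let $\chi_0=\chi(\rho)$, extended by zero, and $\chi_1=\chi(4r/t)$.

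Fix $0<\delta\le\frac12$. **Scattering data** are pairs $(a,N)$ of the following kind.

- The amplitude $a:\mathbb H\to\mathbb C$ is smooth. It and all its derivatives along Lorentz generators are $O((y^0)^{-n})$ for every $n$.
- The news $N(u,\omega)$ is a smooth real symmetric trace-free $3\times3$ matrix with $N\omega=0$ and $|(\langle u\rangle\partial_u)^j\nabla_\omega^iN|\le C_{ij}\langle u\rangle^{-1-\delta}$ for all $i,j$. We regard it as a spacetime tensor with zero time components.

There is no size restriction and no compatibility condition. In particular, the memory $\int N\,du$ is arbitrary. The data determine a free gravitational wave, a Coulomb field and a potential:

$$h^R=-\frac1{2\pi}\int_{S^2}N(t-x\cdot\omega',\omega')\,d\omega',$$

$$h^C_{\mu\nu}=\frac1{4\pi}\int_{\mathbb H}\frac{|a(p)|^2(p_\mu p_\nu+\frac12\eta_{\mu\nu})}{\sqrt{(p\cdot X)^2+X\cdot X}}\,dp+\partial_\mu\xi_\nu+\partial_\nu\xi_\mu, \tag{2}$$

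$$\sigma(y)=-\frac1{16\pi}\int_{\mathbb H}\frac{e^{-2d(y,p)}}{\sinh d(y,p)}|a(p)|^2dp .$$

Here $\xi=\frac1{4\pi}P\log s$, and $P=\frac12\int|a(p)|^2p\,dp$ is the energy–momentum of the matter.

Let $\Gamma_{\nu\alpha\beta}$ be the Christoffel symbols of the first kind, and $\Gamma_\nu(g)=g^{\alpha\beta}\Gamma_{\nu\alpha\beta}$. We use the generalized wave gauge $\Gamma(g)=H$, where

$$H=\Box\xi-\chi_1\frac{m(u,\omega)}{r^2}\,du,\qquad m(u,\omega)=\frac14\int_u^\infty|N(u',\omega)|^2du'. \tag{3}$$

**Theorem.** *For all scattering data $(a,N)$ there are $T\ge1$ and a smooth solution $(g,\phi)$ of (1) on $[T,\infty)\times\mathbb R^3$, with $\Gamma(g)=H$, that has the following properties.*

**(i) Asymptotics.** *For every $\varepsilon>0$ and every product $Y^I$ of Poincaré generators,*

$$|Y^I(g-\eta-h^R-h^C)|\lesssim s^{-1+\varepsilon}(\tau_-/s)^{\delta/2},$$

$$\Big|Y^I\Big(\phi-\chi_0\,\rho^{-3/2}\operatorname{Re}\big(a(y)e^{i\rho+i\sigma(y)\log\rho}\big)\Big)\Big|\lesssim s^{-3/2-\delta+\varepsilon}.$$

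*Moreover, $r\,\partial_tg(u+r,r\omega)\to N(u,\omega)$ as $r\to\infty$.*

**(ii) Geometry.** *The slices $t=\mathrm{const}$ are complete Cauchy surfaces. On each of them $\partial^I(g-\eta)=O(r^{-1-|I|+\varepsilon})$ and $\phi$ is Schwartz. Every causal geodesic is future complete. The ADM energy–momentum is*

$$P_{\rm ADM}=\frac12\int_{\mathbb H}|a(y)|^2y\,dy+\frac14\int_{\mathbb R\times S^2}|N|^2\,(1,\omega)\,du\,d\omega. \tag{4}$$

**(iii) Small data.** *For each bounded set $B$ of data, one can take $T=1$ for all data in $\epsilon B$ once $\epsilon>0$ is small enough.*

**(iv) Uniqueness.** *The solution is regular in the sense of §4.2. Any two regular solutions with the same data coincide for large $t$.*

Thus $(a,N)\mapsto(g,\phi)$ is a well-defined modified wave operator. Since $\sigma<0$ unless $a\equiv0$, the phase correction is present whenever there is matter. We do not claim asymptotic completeness, or uniqueness outside the class in (iv).

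### 1.3 Method

We first solve the equations up to a Schwartz error. We then remove the error by a backward energy estimate with weight $s^M$, where $M$ is large compared with the data. Three facts make this possible.

1. The gauge (3) removes the logarithms that wave coordinates produce at null infinity. It is in the spirit of Blanchet's radiative coordinates [Bl].
2. The weak null structure [LR] of the linearized equations follows from counting boost weights (Lemmas 3 and 7).
3. To leading order, a change of metric changes only the phase of $\phi$, while the mean source of the metric depends only on its modulus (Lemma 8). A similar structure is used in [GV].

Oscillations are handled by two-scale profiles as in [CB]. Backward energy estimates with interior weights go back to [LS].

## 2. Weighted classes

All functions are smooth on $\{t\ge1\}$, where $1/s\le q\le2$. A *weight* is a product of real powers of $s,\tau_+,\tau_-$. Let $Z$ range over $\partial_\mu$, $\Omega_{\mu\nu}=X_\mu\partial_\nu-X_\nu\partial_\mu$ and $X^\mu\partial_\mu$. Define

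$$\mathcal A(w)=\{f:\ |Z^If|\le C_{I,\varepsilon}\,w\,s^\varepsilon\text{ for all }I\text{ and }\varepsilon>0\}.$$

For tensors this refers to Cartesian components. A function is *negligible* if it lies in every $\mathcal A(s^{-n})$, that is, if it is Schwartz. A function that is smooth on $\{t\ge0\}\setminus0$ and homogeneous of degree $n$ lies in $\mathcal A(s^n)$, with no $\varepsilon$ loss.

Put $\ell_\mu=X_\mu/s$. Then $\ell\cdot\ell\in\mathcal A(q)$ and

$$\partial_\mu=\ell_\mu\sum_\nu\ell_\nu\partial_\nu+s^{-1}\sum_\nu\ell_\nu\Omega_{\nu\mu}.$$

The standard inequality $\tau|\partial f|\lesssim\sum|Zf|$ gives $\partial:\mathcal A(w)\to\mathcal A(w/\tau)$. So for $f\in\mathcal A(w)$,

$$\partial_\mu f=\ell_\mu f'+\mathcal A(w/s),\qquad \partial_\mu\partial_\nu f=\ell_\mu\ell_\nu f''+\mathcal A\big(w/(s\tau)\big), \tag{5}$$

with $f'\in\mathcal A(w/\tau)$ and $f''\in\mathcal A(w/\tau^2)$.

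**Lemma 1.** *If $f\in\mathcal A(s^n)$ for some $n$ and $|f|\lesssim w$, then $f\in\mathcal A(w)$.*

*Proof.* From each point there is a unit-time integral curve of $Z$ or of $-Z$ in $\{t\ge1\}$. Weights change by bounded factors along it. The Landau–Kolmogorov inequality on this curve gives $|Zf|\lesssim_j w^{1-1/j}s^{C/j}$ for all $j\ge2$, with $C$ independent of $j$. Hence $|Zf|\lesssim ws^\varepsilon$. Now iterate. ∎

The advanced Green operator is

$$Gf(t,x)=-\frac1{4\pi}\int f(t+|z|,x+z)\frac{dz}{|z|},\qquad \Box Gf=f.$$

**Lemma 2.** *Let $w=\tau_-^b\tau_+^{-c}s^{-\alpha}$ with $b,c\ge0$ and $\alpha>1$. Then $G$ maps $\mathcal A(w/(s\tau))$ to $\mathcal A(w)$, and $\Box$ is injective on $\mathcal A(w)$.*

*Proof.* The operator $G$ commutes with the Poincaré generators, and $[X^\mu\partial_\mu,G]=2G$. So it suffices to bound $|Gf|$.

The function $u$ is nondecreasing along future null rays, and $\tau_-^b\tau_+^{-c}$ is nonincreasing in $u$. We may therefore take this factor out of the integral. With $v=t+r$, the radial solution formula gives

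$$|G(\tau^{-1}s^{-1-\alpha+\varepsilon})|\lesssim\frac1r\int_u^v\frac{du'}{\langle u'\rangle}\int_v^\infty v'^{-\alpha+\varepsilon}dv'\lesssim s^{-\alpha+2\varepsilon}.$$

For the last step, treat $r\le t/2$ and $r\ge t/2$ separately.

If $f\in\mathcal A(w)$ and $\Box f=0$, Kirchhoff's formula from time $t+R$ gives $|f(t,x)|\le C_{t,x}R^{1-\alpha+\varepsilon}$. Let $R\to\infty$. ∎

Set $\kappa=\delta/8$. Assign *type* $1$ to the covector $\ell$, type $0$ to the four covectors $s\,d\ell_\mu$, and type $-1$ to $ds$. A *basic tensor* is a tensor product of these, and its type is the sum of the types of its factors. Its components are homogeneous of degree zero.

Let $\mathcal T_p(w)$ consist of the finite sums of terms $fe$, where $e$ is a basic $p$-tensor of some type $j$ and $f\in\mathcal A(wq^{-\kappa j})$.

**Lemma 3.**

(a) $\mathcal A(wq^{p\kappa})\subset\mathcal T_p(w)\subset\mathcal A(wq^{-p\kappa})$.

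(b) *Tensor products multiply the weights $w$. Permutations and $\eta$-contractions preserve them.*

(c) *For $p\le3$, $\partial$ maps $\mathcal T_p(w)$ to $\mathcal T_{p+1}(wq^\kappa/\tau)$.*

(d) *If $h\in\mathcal A(1/s)$ is a 2-tensor with $h(\ell,\ell)\in\mathcal A(q^\kappa/s)$, then $h\in\mathcal T_2(q^{-\kappa}/s)$.*

*Proof.* Parts (a) and (d) follow by expanding with $dX_\mu=s\,d\ell_\mu+\ell_\mu ds$. In (d), the coefficient of $ds\otimes ds$ is $h(\ell,\ell)$.

For (b), the $\eta$-product of covectors of types $i$ and $j$ lies in $\mathcal A(q^{\kappa(i+j)})$. Indeed, it is $\ell\cdot\ell\in\mathcal A(q)$ if $i+j=2$, it is $X^\nu\partial_\nu\ell_\mu=0$ if $i+j=1$, and it lies in $\mathcal A(1)$ otherwise.

For (c), (5) gives $\partial(fe)=f'\ell\otimes e+\mathcal A(wq^{1-p\kappa}/\tau)$. The first term is in the required class because $\ell\otimes e$ has type $j+1$. The second is covered by (a), since $2(p+1)\kappa\le1$. ∎

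For $\beta\ge\delta$ put $w_\beta=\tau_-^\delta s^{-1-\beta}q^{-2\kappa}$. For $p=1,2$,

$$\mathcal A(\tau_-^\delta s^{-1-\beta})\subset\mathcal T_p(w_\beta)\subset\mathcal A\big((\tau_-/\tau_+)^{\delta/2}s^{-1-\beta+\delta/2}\big). \tag{6}$$

**Lemma 4.** *For $p=1,2$, $G$ maps $\mathcal T_p(w_\beta/(s\tau))$ to $\mathcal T_p(w_\beta)$, and $\Box$ is injective on $\mathcal T_p(w_\beta)$.*

*Proof.* Lemma 2 applies to $w^{(j)}=w_\beta q^{-\kappa j}$ for $|j|\le2$. This gives injectivity.

Let $e$ be basic of type $j$ and let $f\in\mathcal A(w^{(j)}/(s\tau))$. Then $Gf\in\mathcal A(w^{(j)})$. Homogeneity gives $\ell^\mu\partial_\mu e=0$, so by (5),

$$\Box(e\,Gf)-fe=2\partial^\mu Gf\,\partial_\mu e+Gf\,\Box e\in\mathcal A(w^{(j)}s^{-2})\subset\mathcal A\big(w^{(-2)}/(s\tau)\big).$$

Both parts of Lemma 2 now give $G(fe)-e\,Gf\in\mathcal A(w^{(-2)})\subset\mathcal T_p(w_\beta)$. ∎

## 3. The asymptotic fields

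**Lemma 5.** *The tensor $h^R$ is trace-free and divergence-free, and $\Box h^R=0$. Moreover,*

$$|Z^Ih^R|\lesssim s^{-1}\tau_+^{-\delta},\qquad h^R(\ell,\ell)\in\mathcal A(q^\delta/s),\qquad \partial h^R=\frac{\chi_1}r\,du\otimes N+\mathcal A(s^{-2}).$$

*Proof.* The first sentence holds for each plane wave in the integral.

Write $J[F]=\int F(t-x\cdot\omega',\omega')d\omega'$, and let $\nabla^j$ denote the Cartesian components of the spherical gradient. Integration by parts on $S^2$ gives

$$\int\big(x^j-(x\cdot\omega')\omega'^j\big)\,\partial_uF(t-x\cdot\omega',\omega')\,d\omega'=J[\nabla^jF-2\omega^jF]. \tag{7}$$

For each $Z$ we have $ZJ[F]=J[F_Z]$, where $F_Z$ is a combination of $F,\partial_uF,u\partial_uF,\nabla F$ with coefficients smooth in $\omega$. For boosts this follows from (7), and for the other fields it is immediate. Also,

$$|J[F]|\le\frac{2\pi}r\int_{t-r}^{t+r}\sup_{\omega'}|F(u',\omega')|\,du'. \tag{8}$$

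These two facts prove the first estimate.

Next, $C=-\int_u^\infty N\,du'$ is $O(\tau_+^{-\delta})$, as are all its $\langle u\rangle\partial_u$ and $\nabla$ derivatives. By (7) and $C\omega=0$, we have $x^jJ[N_{ij}]=J[\nabla^jC_{ij}]$. By (8), this function and all its $Z$-derivatives are $O(\tau_-/s+s^{-\delta})=O(q^\delta)$. This proves the second estimate.

For the third, let $F$ satisfy the same bounds as $N$. Let $\hat F(u',z)$ be the mean of $F(u',\cdot)$ over the circle $\omega'\cdot\omega=z$. The divergence theorem on spherical caps gives $|\partial_z\hat F|\le\sup_{S^2}|\Delta F(u',\cdot)|$. For $r\ge t/4$,

$$-\frac{J[\partial_uF]}{2\pi}=\frac1r\Big(F(u,\omega)-F(t+r,-\omega)-\int_{-1}^1(\partial_z\hat F)(t-rz,z)\,dz\Big)=\frac{F(u,\omega)}r+O(s^{-2}).$$

Take $F=(1,-\omega)\otimes N$. For $r\le t/2$, both $\partial h^R$ and $\chi_1N/r$ are $O(s^{-2})$. Lemma 1 completes the proof. ∎

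**Lemma 6.** *The tensor $h^C$ is smooth on $\{t\ge0\}\setminus0$ and homogeneous of degree $-1$. It satisfies*

$$\Box h^C=-|a|^2\rho^{-3}\big(y\otimes y+\tfrac12\eta\big)+2\partial_{(\mu}\Box\xi_{\nu)},\qquad h^C(\ell,\ell)\in\mathcal A(q/s),\qquad h^C(y,y)=-\frac{2\sigma}\rho .$$

*In particular, $\sigma$ and its Lorentz derivatives grow at most polynomially in $y^0$.*

*Proof.* Let $f=|a|^2\rho^{-3}(y\otimes y+\frac12\eta)$, extended by zero outside the cone. Since $a$ is rapidly decreasing, $f$ is smooth away from $0$. Hence $Gf$ is smooth on $\{t\ge0\}\setminus0$ and homogeneous of degree $-1$.

The kernel of $G$ is $-\frac1{2\pi}1_{t'>t}\,\delta_0((X'-X)\cdot(X'-X))$, where $\delta_0$ is the Dirac mass. Write $X'=\rho'p$, so that $dX'=\rho'^3d\rho'dp$, and integrate in $\rho'$. This identifies $-Gf$ with the integral term in (2).

On the cone $X\cdot X=0$, the integral term contributes $-P\cdot X/2\pi$ to $h^C(X,X)$, and $\xi$ contributes $+P\cdot X/2\pi$. So $h^C(\ell,\ell)$ is a smooth homogeneous multiple of $\ell\cdot\ell$.

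Finally, $p\cdot y=-\cosh d$, and therefore

$$\rho\,h^C(y,y)=\frac1{8\pi}\int|a|^2\Big(\frac{\cosh 2d}{\sinh d}-2\cosh d\Big)dp=-2\sigma(y).\qquad∎$$

## 4. Solution to infinite order

### 4.1 Reduced equations

We use the standard identity (see [LSKOR])

$$\operatorname{Ric}_{\mu\nu}=-\tfrac12g^{\alpha\beta}\partial_\alpha\partial_\beta g_{\mu\nu}+\nabla_{(\mu}\Gamma_{\nu)}+Q_{\mu\nu}, \tag{9}$$

$$Q_{\mu\nu}=g^{\alpha\beta}g^{\gamma\lambda}\big(\partial_\gamma g_{\alpha\mu}\partial_\lambda g_{\beta\nu}-\Gamma_{\mu\alpha\gamma}\Gamma_{\nu\beta\lambda}\big),$$

in which $\Gamma_\nu$ is differentiated as a covector. Define $\mathcal F=(\mathcal E,\mathcal K)$ by

$$\mathcal E=\mathcal V(g)+2S,\qquad \mathcal V(g)=g^{\alpha\beta}\partial_\alpha\partial_\beta g-2\nabla_{(\mu}H_{\nu)}-2Q,\qquad \mathcal K=\Box_g\phi-\phi .$$

With $\Upsilon=\Gamma(g)-H$, we have

$$\mathcal E=-2\big(\operatorname{Ric}-S-\nabla_{(\mu}\Upsilon_{\nu)}\big). \tag{10}$$

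The contracted Bianchi identity then gives, for every $(g,\phi)$,

$$\nabla^\mu\nabla_\mu\Upsilon_\nu+\operatorname{Ric}_\nu{}^\mu\Upsilon_\mu=\nabla^\mu\mathcal E_{\mu\nu}-\tfrac12\nabla_\nu\operatorname{tr}_g\mathcal E-2\mathcal K\,\partial_\nu\phi. \tag{11}$$

### 4.2 Profiles

Let $\theta\in\mathbb R/2\pi\mathbb Z$. Let $\mathcal I^\alpha$ be the space of smooth functions $F(X,\theta)$ supported in $\{\rho\ge1\}$ such that

$$|(\rho\partial_\rho)^j\Omega^I\partial_\theta^lF|\lesssim\rho^{-\alpha+\varepsilon}(y^0)^{-n}\quad\text{for all }j,I,l,n\text{ and }\varepsilon>0.$$

On $\{\rho\ge1\}$ we have $\tau_-=1$, and $\tau_+/\rho$ and $s/\rho$ are bounded above and below by constant multiples of powers of $y^0$. This gives the following rules.

- If $w=\tau_-^b\tau_+^{c}s^{c'}$, then $\mathcal A(w)\,\mathcal I^\alpha\subset\mathcal I^{\alpha-c-c'}$. The $\theta$-independent elements of $\mathcal I^{-c-c'}$ lie in $\mathcal A(w)$.
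- We have $\mathcal I^\alpha\mathcal I^{\alpha'}\subset\mathcal I^{\alpha+\alpha'}$ and $\partial_\mu\mathcal I^\alpha\subset\mathcal I^{\alpha+1}$.
- Multiplication by $y^\mu$, $\sigma$ or $\rho^{i\sigma}$ preserves $\mathcal I^\alpha$.

In particular, $\mathcal T_p(w_\beta)\,\mathcal I^\alpha\subset\mathcal I^{\alpha+1+\beta}$.

A *profile* is a function $F=\bar F+\tilde F$ whose $\theta$-mean $\bar F$ lies in some $\mathcal A(w)$ and whose oscillatory part $\tilde F$ lies in some $\mathcal I^\alpha$. It is negligible if $\bar F$ is negligible and $\tilde F$ lies in every $\mathcal I^\alpha$. Complex conjugation is denoted by $*$.

Differential expressions act on profiles with $\partial_\mu$ replaced by $D_\mu=\partial_\mu-y_\mu\partial_\theta$. This is compatible with the substitution $\theta=\rho+c$ for every constant $c$. Hence identities such as (11) hold for profiles. We have

$$\eta^{\alpha\beta}D_\alpha D_\beta=-\partial_\theta^2-(2\partial_\rho+3/\rho)\partial_\theta+\Box. \tag{12}$$

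In this section $g^{\alpha\beta}$ denotes a fixed smooth, compactly supported function of $g-\eta$ that equals $g^{-1}$ when $|g-\eta|\le\frac1{10}$. All our metrics tend to $\eta$ as $s\to\infty$. So this convention matters only for bounded $X$ and causes only negligible errors.

For $p$-tensor profiles, with $p=1,2$ and $\beta\ge\delta$, define

$$\mathfrak K^\beta=\{k:\bar k\in\mathcal T_p(w_\beta),\ \tilde k\in\mathcal I^{3+\beta}\},\qquad \mathfrak S^\beta=\{f:\bar f\in\mathcal T_p(w_\beta/(s\tau)),\ \tilde f\in\mathcal I^{3+\beta}\}.$$

Note that $\mathcal I^{3+\beta}\subset\mathfrak S^\beta$. Put $L_0k=\Box\bar k-\partial_\theta^2\tilde k$. By Lemma 4,

$$L_0\text{ is injective on }\mathfrak K^\delta,\qquad \mathfrak S^\beta\subset L_0\mathfrak K^\beta. \tag{13}$$

Let $\Pi$ be the projection onto the harmonics $e^{\pm i\theta}$. For pairs consisting of a real symmetric 2-tensor and a real scalar, set

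$$\mathcal X^\beta=\mathfrak K^\beta\times\{\psi\in\mathcal I^{3/2+\beta}:(1-\Pi)\psi\in\mathcal I^{5/2+\beta}\},\qquad \mathcal Y^\beta=\mathfrak S^\beta\times\mathcal I^{5/2+\beta}.$$

The first approximation is $U_0=(\eta+h_0+h^{\rm osc},\phi_0)$, where $h_0=h^R+h^C$ and

$$A=\chi_0\,a\,\rho^{-3/2+i\sigma},\qquad\phi_0=\operatorname{Re}(Ae^{i\theta}),\qquad h^{\rm osc}=\tfrac14\operatorname{Re}(A^2e^{2i\theta})\big(y\otimes y-\tfrac12\eta\big).$$

**Definition.** A solution of (1) on $\{t\ge T\}$ is *regular* with data $(a,N)$ if $\Gamma(g)=H$ and $(g,\phi)-U|_{\theta=\rho}$ is negligible for some $U\in U_0+\mathcal X^\delta$.

If $(\eta+h,\phi)\in U_0+\mathcal X^\delta$, then Lemmas 3(d), 5 and 6, together with (6), give

$$\bar h\in\mathcal A(1/s)\cap\mathcal T_2(q^{-\kappa}/s),\qquad\tilde h\in\mathcal I^3,\qquad\big(\bar h(y,y)+2\sigma/\rho\big)\mathcal I^\alpha\subset\mathcal I^{\alpha+1+\delta}. \tag{14}$$

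Also $H\in\mathcal A(s^{-2})$.

### 4.3 The linearized equations

**Lemma 7.** *Let $g=\eta+h$ satisfy (14). Let $\mathcal Pk$ be $g^{\alpha\beta}D_\alpha D_\beta k$ plus a linear combination of $g$-contractions of*

$$Dh\otimes Dk,\quad D^2h\otimes k,\quad Dh\otimes Dh\otimes k,\quad H\otimes Dk,\quad H\otimes Dh\otimes k.$$

*Then $\mathcal P-L_0$ maps $\mathfrak K^\beta$ to $\mathfrak S^{\beta+\kappa}$.*

*Proof.* By (12), $\mathcal P\tilde k=-\partial_\theta^2\tilde k+\mathcal I^{4+\beta}$. Replacing $h$ by $\bar h$ in $\mathcal P\bar k$ also changes it by an element of $\mathcal I^{4+\beta}$. After this replacement, $\mathcal P\bar k-\Box\bar k$ has two kinds of terms.

Terms of the first kind are $\eta$-contractions of $\partial^j\bar h\otimes\partial^{2-j}\bar k$, for $j=0,1,2$. By Lemma 3 they lie in

$$\mathcal T_p\Big(\frac{q^{-\kappa}}s\cdot w_\beta\cdot\frac{q^{2\kappa}}{\tau^2}\Big)\subset\mathcal T_p\Big(\frac{w_{\beta+\kappa}}{s\tau}\Big),$$

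because $q^\kappa/\tau\le s^{-\kappa}$.

Every other term contains either $H$ or two factors in $\mathcal A(1/s)$, and it contains at least one derivative. It therefore lies in $\mathcal A(w_\beta q^{-2\kappa}/(s^2\tau))\subset\mathcal T_p(w_\beta q^{-4\kappa}/(s^2\tau))$. This suffices because $q^{-4\kappa}/s\le s^{-\kappa}$. ∎

Define the model operator $\mathcal L=(\mathcal L_1,\mathcal L_2)$ by

$$\mathcal L_1(k,\psi)=L_0k+4\,\partial_\theta\phi_0\,\partial_\theta\Pi\psi\;y\otimes y+2\phi_0\,\Pi\psi\;\eta,$$

$$\mathcal L_2(k,\psi)=-(\partial_\theta^2+1)\psi-\Big(2\partial_\rho+\frac3\rho\Big)\partial_\theta\Pi\psi-\frac{2\sigma}\rho\Pi\psi+\bar k(y,y)\phi_0 .$$

**Lemma 8.** *Let $\beta\ge\delta$.*

(a) *Every element of $\mathcal Y^\beta$ equals $\mathcal LW$, up to a negligible error, for some $W\in\mathcal X^\beta$.*

(b) *If $W\in\mathcal X^\delta$ and $\mathcal LW\in\mathcal Y^\beta$, then $W\in\mathcal X^\beta$.*

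*Proof.* Consider $\mathcal L(k,\psi)=(f,F)\in\mathcal Y^\beta$. Write

$$\Pi\psi=\operatorname{Re}(b\rho^{-3/2+i\sigma}e^{i\theta}),\qquad \Pi F=\operatorname{Re}(F_1\rho^{-3/2+i\sigma}e^{i\theta}),$$

so that $F_1\in\mathcal I^{1+\beta}$. The first harmonic of the second equation and the mean of the first equation are

$$-2i\partial_\rho b+\chi_0\,a\,\bar k(y,y)=F_1, \tag{15}$$

$$\Box\bar k+2\chi_0\rho^{-3}\operatorname{Re}(a^*b)\big(y\otimes y+\tfrac12\eta\big)=\bar f. \tag{16}$$

The remaining equations determine $(1-\Pi)\psi$ and $\tilde k$ uniquely, by inverting $\partial_\theta^2+1$ and $\partial_\theta^2$ on the remaining harmonics. If $b\in\mathcal I^\beta$, they give $(1-\Pi)\psi\in\mathcal I^{5/2+\beta}$ and $\tilde k\in\mathcal I^{3+\beta}$.

(a) Set $b_1=\frac{\chi_0}{2i}\int_\rho^\infty F_1\,d\rho'\in\mathcal I^\beta$, integrating at fixed $y$. Use Lemma 4 to solve (16) with $b=b_1$. Then set

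$$b_2=-\frac{\chi_0\,a}{2i}\int_\rho^\infty\bar k(y,y)\,d\rho'\in\mathcal I^\beta.$$

Since $\operatorname{Re}(a^*b_2)=0$, the function $b=b_1+b_2$ still satisfies (16). It satisfies (15) for $\rho\ge2$. The error is rapidly decreasing in $y^0$ and supported in $\rho\le2$, so it is negligible.

(b) Multiply (15) by $a^*$ and take imaginary parts. This gives $-2\partial_\rho\operatorname{Re}(a^*b)=\operatorname{Im}(a^*F_1)$. Integration from $\rho=\infty$, where $b$ vanishes, gives $\operatorname{Re}(a^*b)\in\mathcal I^\beta$. Then (16) and Lemma 4 give $\bar k\in\mathcal T_2(w_\beta)$. Finally, (15) gives $b\in\mathcal I^\beta$. ∎

**Lemma 9.**

(a) $\mathcal F(U_0)\in\mathcal Y^\delta$.

(b) *If $U\in U_0+\mathcal X^\delta$ and $W\in\mathcal X^\beta$, then $\mathcal F(U+W)-\mathcal F(U)-\mathcal LW\in\mathcal Y^{\beta+\kappa}$.*

*Proof.* (a) By (12) and (14),

$$\mathcal K(U_0)=-(2\partial_\rho+3/\rho)\partial_\theta\phi_0-(2\sigma/\rho)\phi_0+\mathcal I^{5/2+\delta}.$$

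The explicit terms cancel for $\rho\ge2$.

Modulo $\mathcal I^4$ we have $\mathcal V(\eta+h_0+h^{\rm osc})=\mathcal V(\eta+h_0)+4h^{\rm osc}$ and

$$2S=2(\partial_\theta\phi_0)^2y\otimes y+\phi_0^2\eta=|A|^2\big(y\otimes y+\tfrac12\eta\big)-4h^{\rm osc}. \tag{17}$$

So the leading oscillations cancel.

We compute $\mathcal V(\eta+h_0)$ modulo $\mathcal A(\tau_-^\delta s^{-2-\delta}/\tau)$. This class lies in $\mathfrak S^\delta$, and it contains $\mathcal A(s^{-3}/\tau_+)$ and $\mathcal A(q^\delta s^{-2}\tau^{-2})$.

The cubic terms and $\Gamma^\lambda_{\mu\nu}H_\lambda$ lie in $\mathcal A(s^{-3}/\tau)$ and can be dropped. The term $h_0^{\alpha\beta}\partial_\alpha\partial_\beta h_0$ can also be dropped, by (5) and $h_0(\ell,\ell)\in\mathcal A(q^\delta/s)$.

In $Q$ we may replace $\partial g$ by $\chi_1du\otimes N/r$. Since $du$ is null and $N$ annihilates it, only the product of Christoffel symbols contributes. Thus

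$$-2Q\equiv\frac{\chi_1^2|N|^2}{2r^2}\,du\otimes du .$$

Since $\partial_um=-\frac14|N|^2$ and $\chi_1m\in\mathcal A(1/\tau_+)$,

$$-2\partial_{(\mu}H_{\nu)}\equiv-2\partial_{(\mu}\Box\xi_{\nu)}-\frac{\chi_1|N|^2}{2r^2}\,du\otimes du .$$

The two terms containing $N$ cancel up to $\mathcal A(s^{-4})$. By Lemma 6,

$$\mathcal V(\eta+h_0)\equiv-|a|^2\rho^{-3}\big(y\otimes y+\tfrac12\eta\big).$$

This cancels the mean of (17) up to a negligible term.

(b) We show that $(\mathcal F'(U)-\mathcal L)W\in\mathcal Y^{\beta+\kappa}$. The bounds are uniform along the segment from $U$ to $U+W$, so integration then proves the claim. Write $U=(g,\phi)$ and $W=(k,\psi)$.

Lemma 7 applies to $\mathcal V'(g)k$. The linearization of $2S$ is $4D_{(\mu}\phi D_{\nu)}\psi+2\phi\psi g+\phi^2k$. We have $\phi-\phi_0\in\mathcal I^{3/2+\delta}$ and $D\psi=-y\,\partial_\theta\Pi\psi+\mathcal I^{5/2+\beta}$. So this linearization equals the last two terms of $\mathcal L_1W$ modulo $\mathcal I^{3+\beta+\delta}$.

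In $\mathcal K'(U)W$, the terms that come from Christoffel symbols lie in $\mathcal I^{7/2+\beta}$. By (12), modulo the same space,

$$\mathcal K'(U)W=-(\partial_\theta^2+1)\psi-(2\partial_\rho+3/\rho)\partial_\theta\Pi\psi+\bar h(y,y)\Pi\psi-\bar k(y,y)\partial_\theta^2\phi .$$

By (14), this is $\mathcal L_2W+\mathcal I^{5/2+\beta+\delta}$. ∎

**Proposition 10.** *There is $U\in U_0+\mathcal X^\delta$ with $\mathcal F(U)$ negligible. It is unique up to a negligible profile, and its gauge defect $\Upsilon$ is negligible.*

*Proof.* Put $\beta_j=\delta+j\kappa$. Suppose $\mathcal F(U_j)\in\mathcal Y^{\beta_j}$, which holds for $j=0$ by Lemma 9(a). Choose $W_j\in\mathcal X^{\beta_j}$ with $\mathcal LW_j+\mathcal F(U_j)$ negligible, and set $U_{j+1}=U_j+W_j$. Lemma 9(b) gives $\mathcal F(U_{j+1})\in\mathcal Y^{\beta_{j+1}}$.

Let $U=U_0+\sum_j\chi(s/R_j)W_j$. If $R_j\to\infty$ fast enough, the usual Borel summation argument and (6) give $U-U_j\in\mathcal X^{\beta_j}$ for all $j$. By (6), $\mathcal L\mathcal X^\beta\subset\mathcal Y^{\beta-3}$ for large $\beta$. So Lemma 9(b) shows that $\mathcal F(U)$ is negligible.

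If two such profiles differ by $W\in\mathcal X^\beta$, Lemmas 9(b) and 8(b) give $W\in\mathcal X^{\beta+\kappa}$. By induction $W$ is negligible.

We next check that $\Upsilon\in\mathfrak K^\delta$. The nonlinear part of $\Gamma(g)$ lies in $\mathcal A(s^{-2})+\mathcal I^4$, and $H\in\mathcal A(s^{-2})$. The linear part of $\Gamma(g)$ is $D^\alpha(h_{\alpha\nu}-\frac12\eta_{\alpha\nu}\operatorname{tr}h)$, and we treat the pieces of $h$ in turn.

- It vanishes on $h^R$ and maps $h^C$ into $\mathcal A(s^{-2})$.
- It maps $\mathfrak K^\delta$ into $\mathfrak K^\delta$, by Lemma 3.
- It maps $h^{\rm osc}$ into $\mathcal I^4$. Indeed, the trace reversal of $y\otimes y-\frac12\eta$ is $y\otimes y+\eta$, which annihilates $y$.

By (11), $\mathcal P\Upsilon$ is negligible for an operator $\mathcal P$ of the form in Lemma 7. If $\Upsilon\in\mathfrak K^\beta$, then $L_0\Upsilon\in\mathfrak S^{\beta+\kappa}$, and (13) gives $\Upsilon\in\mathfrak K^{\beta+\kappa}$. Hence $\Upsilon$ is negligible. ∎

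## 5. The exact solution

Let $V=(g_*,\phi_*)=U|_{\theta=\rho}$. Then $\mathcal F(V)$ and $\Gamma(g_*)-H$ are negligible. The bounds on $h^R$ and $h^C$ have no $\varepsilon$ loss, so (6) gives $|Z^I\bar h|\lesssim\tau^{1/2}/s$. It follows that, with no $\varepsilon$ loss,

$$|g_*-\eta|\lesssim\frac{\tau^{1/2}}s,\quad|\partial g_*|\lesssim\frac1s,\quad|\partial^{n+2}g_*|\lesssim\frac1{s\tau},\quad|\partial^n\phi_*|\lesssim s^{-3/2}\qquad(n\ge0). \tag{18}$$

For the last bound, note that $\sigma$ is real and that derivatives of $\sigma\log\rho$ gain a factor $\rho^{-1+\varepsilon}$, up to powers of $y^0$. Also $|\partial^nH|\lesssim s^{-2}$.

### 5.1 Energy estimates

Put $\lambda=2t+s$, which is comparable to $s$, and $\Lambda_M=\lambda^{2M}\tau_+^2$. Define

$$\|F\|_M^2=\int_{t\ge T}\Lambda_M|F|^2\,\frac{dX}s,\qquad|f|_0=|\partial f|+|f|/\tau,\qquad|f|_1=|\partial f|+|f|.$$

**Lemma 11.** *There are absolute constants $0<c_0\le\frac1{10}$ and $C$ with the following property. Suppose $|g-\eta|\le\min(c_0,Kq)$ and $|\partial g|\le K/s$ on $\{t\ge T\}$. Then for $M\ge M_0(K)$, $\iota\in\{0,1\}$ and negligible $f$,*

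$$\sup_{t\ge T}\int\Lambda_M|f|_\iota^2\,dx+M\big\||f|_\iota\big\|_M^2\le\frac CM\big\|s\,(g^{\alpha\beta}\partial_\alpha\partial_\beta-\iota)f\big\|_M^2 .$$

*Proof.* Let $c_1$ be a small absolute constant. Put $\zeta=\iota+c_1^2M^2\lambda^{-2}$ and $e=|\partial f|^2+\zeta f^2$, and define

$$\mathcal J^\alpha=-g^{\alpha\beta}\partial_\beta f\,\partial_tf+\tfrac12\delta_0^\alpha\big(g^{\beta\gamma}\partial_\beta f\partial_\gamma f+\zeta f^2\big).$$

With $F=(g^{\alpha\beta}\partial_\alpha\partial_\beta-\iota)f$, we have

$$\partial_\alpha\mathcal J^\alpha=-F\,\partial_tf+O\big((K+1+c_1M)\,e/s\big).$$

For small $c_0$ we have $\mathcal J^0\simeq e$ and $\mathcal J^\alpha\partial_\alpha\lambda\gtrsim e$, since $\partial_t\lambda\ge2$ and $|\nabla_x\lambda|\le1$. The quantity $\mathcal J^\alpha\partial_\alpha u$ is nonnegative when $g=\eta$. In general it is therefore at least $-CKqe$. Also $q/\tau_+=1/s$ where $u>0$.

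Choose $c_1$ small and then $M$ large compared with $K+1$. We obtain

$$\partial_\alpha(\Lambda_M\mathcal J^\alpha)\ge\Lambda_M\big(cMe/s-|F||\partial_tf|\big).$$

Integrate over $[t,\infty)\times\mathbb R^3$ and apply Cauchy–Schwarz. This proves the estimate with $e$ in place of $|f|_\iota^2$, which settles the case $\iota=1$.

For $\iota=0$ we use the Hardy inequality

$$\int\tau_-^{-2}\Phi^2\,dx\lesssim\int\tau_+^2\big(|\partial_r\Phi|^2+s^{-2}\Phi^2\big)dx. \tag{19}$$

To prove it, note that $-\partial_r(\tau_+/\tau_-)=\tau_-^{-2}$. Integration by parts gives $\|\Phi/\tau_-\|_{L^2}\le2\|\tau_+(\partial_r+1/r)\Phi\|_{L^2}$. Apply this to $\chi_1\Phi$, and use $\tau_+\gtrsim s$ on the support of $1-\chi_1$.

Taking $\Phi=\lambda^Mf$ in (19) gives $\int\Lambda_M\tau^{-2}f^2dx\lesssim\int\Lambda_Me\,dx$. The constant is independent of $M$ because $e$ contains $c_1^2M^2\lambda^{-2}f^2$. ∎

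For $W=(k,\psi)$ put

$$[W]_n=\sum_{|I|\le n}\big(|\partial^Ik|_0+s^{-1/2}|\partial^I\psi|_1\big).$$

**Lemma 12.** *Let $V$ satisfy (18), and let $n\ge5$. Let $W$ be negligible on $\{t\ge T\}$, with $[W]_{n-3}\le Ks^{-3}$ and $|g_*+k-\eta|\le c_0$. Put $F=\mathcal F(V+W)-\mathcal F(V)$. Then for all $M\ge M_1$,*

$$[W]_{n-2}\le C_M\,s^{-M}\sum_{|I|\le n}\|s\,\partial^IF\|_M .$$

*The constants $M_1$ and $C_M$ depend only on $n$, $K$ and the bounds for $V$ and $H$. In particular, they do not depend on $T$.*

*Proof.* Let $g=g_*+k$. We claim that for $|I|\le n$,

$$|g^{\alpha\beta}\partial_\alpha\partial_\beta\partial^Ik|+s^{-1/2}|(g^{\alpha\beta}\partial_\alpha\partial_\beta-1)\partial^I\psi|\lesssim s^{-1}[W]_n+|\partial^IF|. \tag{20}$$

Apply $\partial^I$ to the definition of $F$ and expand. Apart from the terms on the left of (20), no factor carries more than $n+1$ derivatives of $W$.

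First consider terms with exactly one factor of $W$. By (18), in the equation for $k$ they are bounded by sums over $|J|\le n$ of

$$s^{-1}|\partial\partial^Jk|+(s\tau)^{-1}|\partial^Jk|+s^{-3/2}|\partial^J\psi|_1 .$$

In the equation for $\psi$ they are bounded by sums of

$$s^{-1}|\partial^J\psi|_1+s^{-3/2}\big(|\partial\partial^Jk|+|\partial^Jk|\big).$$

Since $\tau\le2s$, both bounds are consistent with (20).

Now consider a term with two or more factors of $W$. It contains at most $n+2$ derivatives in total. Since $n\ge5$, all these factors but one carry at most $n-2$ derivatives, and so are $O(s^{-2})$. The remaining factor is $O(s[W]_n)$. This proves (20).

Apply Lemma 11 to $\partial^Ik$ with exponent $M$, and to $\partial^I\psi$ with exponent $M-\frac12$. The result is

$$\sup_t\int\Lambda_M[W]_n^2\,dx+M\|[W]_n\|_M^2\le\frac{C'}M\Big(\|[W]_n\|_M^2+\sum_{|I|\le n}\|s\,\partial^IF\|_M^2\Big),$$

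with $C'$ independent of $M$. For large $M$ the first term on the right is absorbed. Sobolev embedding on unit balls finishes the proof. ∎

### 5.2 Existence and proof of (i)

For $R\ge1$, solve backward in time

$$\mathcal F(V+W_R)-\mathcal F(V)=-(1-\chi(s/R))\,\mathcal F(V),\qquad W_R=0\ \text{ for }t\ge2R.$$

This is a quasilinear wave system with scalar principal part and compactly supported forcing. By standard local theory [Hö, §6.4], it has a smooth solution with compact spatial support. The solution continues as long as its $C^2$ norm stays bounded and the metric stays close to $\eta$. The forcing is negligible uniformly in $R$.

Take $T$ so large that $|g_*-\eta|\le c_0/2$ for $t\ge T$. On a region $\{t\ge T'\}$ with $T'\ge T$, make the bootstrap assumption $[W_R]_2\le\frac{c_0}4s^{-3}$. Lemma 12 with $n=5$ gives $[W_R]_3\le Cs^{-4}$, with $C$ independent of $R$, $T$ and $T'$. If $T\ge8C/c_0$, this improves the assumption. So $W_R$ exists on $\{t\ge T\}$.

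Now apply Lemma 12 successively for $n=5,6,\dots$. The conclusion at each step supplies the hypothesis for the next, and no further smallness is needed. Thus $W_R$ is negligible uniformly in $R$. A subsequence converges locally smoothly to a negligible $W$. The pair $(g,\phi)=V+W$ satisfies $\mathcal F(g,\phi)=0$ and (18).

The gauge defect $\Upsilon$ of $g$ is negligible. By (11) and (18),

$$|g^{\alpha\beta}\partial_\alpha\partial_\beta\Upsilon|\lesssim s^{-1}|\Upsilon|_0.$$

Lemma 11 with large $M$ gives $\Upsilon=0$. By (10), $(g,\phi)$ solves (1).

The solution is regular by construction. The estimates in (i) follow from (6) and the definition of $\mathcal X^\delta$. Together with Lemmas 5 and 6, these also give

$$\partial g=\frac{\chi_1}r\,du\otimes N+O\big(q^{\delta/2}\tau^{-1}s^{-1+\varepsilon}\big). \tag{21}$$

This identifies the limit of $r\,\partial_tg$ and completes (i).

### 5.3 Proof of (iii)

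Every step above is uniform on bounded sets of data. For data in $\epsilon B$, the quantities $U_0-(\eta,0)$, $H$ and $\mathcal F(U_0)$ are $O(\epsilon)$ in every seminorm. The solution operator of Lemma 8(a) is linear, and the bound in Lemma 9(b) is linear in $W$. So every $W_j$ is $O(\epsilon)$.

The radii $R_j$ can be chosen uniformly for the bounded families $W_j/\epsilon$. Hence $g_*-\eta$ is $O(\epsilon)$, and so is every Schwartz seminorm of $\mathcal F(V)$. The constant $C$ in the bootstrap is then $O(\epsilon)$, and $T=1$ works for small $\epsilon$.

### 5.4 Proof of (iv)

Let $U'$ be a profile of a regular solution, and put $F=\mathcal F(U')\in\mathcal Y^\delta$. Then $F|_{\theta=\rho}$ is negligible. We show that $F$ itself is negligible.

Fix $y$, $\theta$ and $\rho\ge1$. The function $\rho'\mapsto F(\rho'y,\theta)$ is $O(\rho^{-n})$ at the first $n$ points $\rho'\ge\rho$ congruent to $\theta$ modulo $2\pi$. Its $n$-th derivative is $O(\rho^{-n})$ on $[\rho,\rho+2\pi n]$. Lagrange interpolation gives $F(\rho y,\theta)=O(\rho^{-n})$, uniformly in $y$ and $\theta$, for every $n$.

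The oscillatory part $\tilde F$ is also rapidly decreasing in $y^0$. By interpolation as in Lemma 1, it is negligible. Hence $\bar F=(F-\tilde F)|_{\theta=\rho}$ is negligible too.

By Proposition 10, two regular solutions therefore differ by a negligible function. Lemma 12 with zero forcing shows that they coincide for large $t$.

## 6. Proof of (ii)

Since $|g-\eta|\le c_0$, the slices are complete Cauchy surfaces. The oscillatory terms vanish for $r>t$. So asymptotic flatness follows from $\bar h\in\mathcal A(1/s)$, and $\phi$ is Schwartz on each slice.

### 6.1 Geodesic completeness

Consider a future causal geodesic with affine velocity $p$, and parametrize it by $t$. Put $v=(1,\dot x)$ and $E=-g(\partial_t,p)\simeq p^0$. The geodesic equation gives $|\frac d{dt}\log E|\lesssim|(\partial_tg)(v,v)|$.

By (18), $|\dot x|^2\le1+Ct^{-1/2}$. So the angular part of $\dot x$ satisfies

$$0\le|\dot x|^2-\dot r^2\le2\dot u+Ct^{-1/2}.$$

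Using (21) and $N\omega=0$, we get

$$\Big|\frac d{dt}\log E\Big|\lesssim\frac{2\dot u+Ct^{-1/2}}{t\,\langle u\rangle^{1+\delta}}+t^{-1-\delta/4}.$$

The function $\int_0^u\langle u'\rangle^{-1-\delta}du'$ is bounded. One integration by parts therefore shows that the right side has bounded integral.

Hence $p^0$ is bounded above and below. The geodesic extends to all $t$, and its affine parameter tends to infinity.

### 6.2 Energy–momentum

Write $g=\eta+h$. Let $\operatorname{Ric}_1$, $\operatorname{Ein}_1$ and $\Gamma_1$ be the parts of the Ricci tensor, the Einstein tensor and $\Gamma$ that are linear in $h$.

The components $\operatorname{Ein}_1^{0\mu}$ are spatial divergences, and their fluxes at infinity are the ADM integrals. Quadratic corrections to those integrands are $O(r^{-3+\varepsilon})$ and do not contribute. Thus

$$P^\mu_{\rm ADM}=\int\operatorname{Ein}_1^{0\mu}\,dx.$$

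By (1), $\operatorname{Ein}_1=O(r^{-4+\varepsilon})$ locally uniformly in $t$. Since $\operatorname{Ein}_1$ is divergence-free, the integral is independent of $t$. We evaluate it as $t\to\infty$.

Put $\Xi=\Gamma-\Gamma_1$. By (9),

$$\operatorname{Ric}_1=S-Q+\tfrac12(g^{\alpha\beta}-\eta^{\alpha\beta})\partial_\alpha\partial_\beta h+\Gamma^\lambda_{\mu\nu}H_\lambda-\partial_{(\mu}\Xi_{\nu)}. \tag{22}$$

Terms in $\mathcal A(q^{\delta/2}\tau^{-2}s^{-2})$, and terms coming from $\mathcal I^{3+\delta}$, tend to zero in $L^1(dx)$. This disposes of the fourth term in (22). It also disposes of the third, by (5) and $\bar h(\ell,\ell)\in\mathcal A(q^{\delta/2}/s)$.

Up to a term coming from $\mathcal I^4$, $\Xi$ equals some $\Xi_0\in\mathcal A(s^{-2}/\tau)$. Spatial derivatives of $\Xi_0$ integrate to zero, and

$$\partial_t\Xi_0+\partial_i(\chi_1\omega^i\Xi_0)\in\mathcal A(s^{-3}/\tau).$$

So the last term of (22) contributes nothing in the limit.

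By (21), we may replace $-Q$ by the trace-free tensor $\chi_1^2|N|^2du\otimes du/(4r^2)$. Its contribution tends to the second term of (4).

By (17), the trace reversal of $S$ is, to leading order,

$$\tfrac12|A|^2y\otimes y-\tfrac12\operatorname{Re}(A^2e^{2i\rho})(y\otimes y+\eta).$$

On a slice of constant $t$ we have $dx=\rho^3dy/y^0$. So the first term contributes $P$ in the limit.

The second term gives integrals $\int b(y)e^{2it/y^0+2i\sigma(y)\log t}dy$ with $b\in L^1(\mathbb H)$. These tend to zero. To see this, approximate $b$ in $L^1$ by smooth functions with compact support avoiding $y^0=1$, the only critical point of $1/y^0$. One integration by parts then gives $O(t^{-1}\log t)$.

This proves (4) and completes the proof of the theorem. ∎
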